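\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Bilinear Prime Tuples}
\author{Claude}
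\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove Schinzel's Hypothesis H, with prime variables, for a general class of systems of bilinear polynomials, one polynomial for each pair of variables. In particular, there are infinitely many primes $pq-p-q$ with $p$ and $q$ prime, and there are arbitrarily large sets of primes in which every pair has this property. We deduce the conjecture of Pomerance and Rubinstein-Salzedo that $2$ is the largest limit point of the real roots of differences of cyclotomic polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $F(x,y)=axy+bx+cy+d$ have integer coefficients, with $a>0$ and $ad\ne bc$. Barring a congruence obstruction, Schinzel's Hypothesis H predicts that $F(p,q)$ is prime for infinitely many pairs of primes $p,q$. We prove the following simultaneous form of this prediction.

\begin{thm}\label{thm:main}
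Let $k\ge2$. For $1\le i<j\le k$, let
\[
F_{ij}(x,y)=a_{ij}xy+b_{ij}x+c_{ij}y+d_{ij}\in\ZZ[x,y],
\]
where $a_{ij}>0$, $c_{ij}\ne0$ and $a_{ij}d_{ij}\ne b_{ij}c_{ij}$. Suppose that no prime divides all the values of $x_1\cdots x_k\prod_{i<j}F_{ij}(x_i,x_j)$ on $\ZZ^k$. Then there are infinitely many tuples of primes $p_1<\dots<p_k$ for which every $F_{ij}(p_i,p_j)$ is prime.

More precisely, if $N_1$ is large and $\log N_{j+1}=(\log N_j)^4$, then the number of such tuples with $N_j<p_j\le2N_j$ for all $j$ is $\gg N_1\cdots N_k(\log N_k)^{-k(2k+1)}$.
\end{thm}

The count shows that these tuples are Zariski dense. When $k=2$ we may exchange the variables, so the only polynomials left out are those of the form $axy+d$. Among them is $xy-2$, the case that Chen's theorem leaves undecided. Allowing two polynomials in the same pair of variables would include the twin prime problem.

For the next three polynomials, the congruence condition is checked at $\pm(1,\dots,1)$.

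\begin{cor}\label{cor:clique}
Let $F$ be one of $xy-x-y$, $xy+x+y$, $(x-1)(y-1)+1$. There are arbitrarily large sets of arbitrarily large primes such that $F(p,q)$ is prime for any two distinct members $p,q$.
\end{cor}

The first polynomial arises in the work of Pomerance and Rubinstein-Salzedo \cite{PRS}. Let $\Phi_n$ be the $n$th cyclotomic polynomial, and let $\mathcal S$ be the set of real $x$ with $\Phi_m(x)=\Phi_n(x)$ for some $m\ne n$. They proved that $\mathcal S\subset[-2,2]$ and conjectured that $2$ is a limit point \cite[Conjecture 7.1]{PRS}. They also showed that this follows from the prime $k$-tuples conjecture, by way of primes with $pq=p+q+r$. We obtain it unconditionally, in a stronger form.

\begin{thm}\label{thm:cyc}
The largest limit point of $\mathcal S$ is $2$, and the smallest is $-2$. For every $\eps>0$, the closure of $\mathcal S$ has continuum many points in $(2-\eps,2)$.
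\end{thm}

For linear systems, results like Theorem \ref{thm:main} go back to Balog \cite{Bal} and Green and Tao \cite{GT}. Corollary \ref{cor:clique} is a multiplicative counterpart of Balog's sets of primes with prime pairwise averages. In two prime variables, Green and Sawhney \cite{GS} treated the norm form $p^2+4q^2$. Richter and Ter\"av\"ainen \cite{RT} found the pattern $\{x,x+y,xy\}$ among the shifted primes $p-1$, and pointed out that $\{x,y,xy\}$ runs into a problem about the Liouville function. That pattern is the case of two primes and the third polynomial in Corollary \ref{cor:clique}. We know of no earlier proof even for the single polynomials $xy\pm(x+y)$, whose prime values are A066938 and A091305 in \cite{OEIS}.

Our analytic input, Theorem \ref{thm:II}, belongs to the determinant method of OpenAI \cite{OAI}. That method has roots in \cite{HR,Pil} and has been developed by L\"u, Wang and Wu (see \cite{Lic}), by Lichtman \cite{Lic}, and by Jiang, Lau and L\"u \cite{JLL}. The closest statement we know is \cite[Theorem 12]{TPC}, which estimates $\Lambda(aq-\nu)$ on average over a family of small cofactors $a$ with arbitrary coefficients.

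From \cite{OAI} we take the determinant equation and its division into arcs, the auxiliary common factor, the removal of thin lattices, and the comparison with independent random lines through a high moment. The major arcs follow Matom\"aki and Radziwi\l\l\ \cite{MR}. Two things are new. First, the long path expansions of those papers are replaced by the matrix Chernoff inequality. Second, our multipliers have a shape that a sieve can impose on several linear polynomials at once, which permits an induction on the variables. No result of the recent preprints is assumed.

\section{Background on sums and lattices}

We write $\e(t)=\exp(2\pi it)$, and $\tau,\mu,\Lambda$ have their usual meanings. Arithmetic functions vanish off the positive integers. For a finite sequence $a$, put $\widehat a(t)=\sum a_nn^{-it}$. We collect some standard facts; see \cite{IK} where no other source is given.

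\begin{prop}[Shiu \cite{Shi}]\label{prop:div}
For fixed $B$, we have $\sum_{n\le N}\tau(bn+h)^B\ll N(\log N)^{O_B(1)}$, uniformly for coprime $b,h$ with $1\le b\le N$ and $|h|\le N$.
\end{prop}

\begin{prop}[Vaughan's identity]\label{prop:vau}
For $n>V$ we have $\Lambda(n)=\Lambda_V^\sharp(n)+\Lambda_V^\flat(n)$, where
\begin{align*}
\Lambda_V^\sharp(n)&=\sum_{d\mid n,\ d\le V^2}\mu(d)\log\frac nd-\sum_{dd'\mid n,\ d\le V^2,\ d'\le V}\mu(d)\Lambda(d'),\\
\Lambda_V^\flat(n)&=\sum_{cd=n,\ d>V}\Lambda(d)\sum_{j\mid c,\ j>V^2}\mu(j).
\end{align*}
\end{prop}

\begin{prop}\label{prop:mean}
Let $a$ be supported on $[1,D]$, and let $\cT\subset[-T,T]$ be $1$-spaced. Then
\[
\int_{-T}^T|\widehat a(t)|^2dt\ll(T+D)\|a\|_2^2,\qquad
\sum_{t\in\cT}|\widehat a(t)|^2\ll(T+D)\log(2D)\|a\|_2^2.
\]
If $T\le D^{O(1)}$ and $|\cT|\le D^{o(1)}$, then the second sum is $\ll D\log(2D)\|a\|_2^2$.
\end{prop}

The last bound is the Hal\'asz--Montgomery inequality, with van der Corput's estimate $\sum_{n\le D}n^{it}\ll D/|t|+D^{1-c}$ for $1\le|t|\le D^{O(1)}$. The next one comes from the Vinogradov--Korobov zero-free region and Siegel's theorem; compare \cite[Lemma 3.9]{MSTT}.

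\begin{prop}\label{prop:mob}
For fixed $B$, we have $\sum\mu(n)n^{-it}\ll D(\log D)^{-B}$ for $|t|\le D^B$, the sum being over any progression in $[1,D]$ with modulus at most $(\log D)^B$.
\end{prop}

\begin{prop}\label{prop:lat}
Let $\Gamma$ be a lattice in a normed plane, with successive minima $\mu_1\le\mu_2$, and let $\mathcal A$ be the area of the unit ball divided by the covolume. Then $\mu_1\mu_2\asymp1/\mathcal A$. There is a basis with $\|\mathbf e_i\|=\mu_i$ and $\|x_1\mathbf e_1+x_2\mathbf e_2\|\asymp\max(\mu_1|x_1|,\mu_2|x_2|)$. The number of points of norm at most $\rho$ is $\ll1+\rho/\mu_1+\rho^2\mathcal A$.
\end{prop}

\begin{prop}\label{prop:exp}
Let $|\theta-j/q|\le q^{-2}$ with $(j,q)=1$, and let $R_1,R_2\ge1$. The matrix $(\e(\theta xy))_{|x|\le R_1,\,|y|\le R_2}$ has squared operator norm $\ll(R_1R_2/q+R_1+R_2+q)\log2q$.
\end{prop}

\begin{prop}[Fundamental lemma]\label{prop:sieve}
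For each $k$ there is $s_0\ge1$ with the following property. For $D>1$ there are weights $\lambda_d^-\in[-1,1]$, supported on squarefree $d\le D$ with no prime factor above $D^{1/s_0}$, such that $\sum_{d\mid n}\lambda_d^-$ is at most the indicator that $n$ has no prime factor up to $D^{1/s_0}$. Moreover,
\[
\sum_d\lambda_d^-\rho(d)\ge\frac12\prod_{\ell\le D^{1/s_0}}(1-\rho(\ell))
\]
for every multiplicative $\rho$ with $0\le\rho(\ell)\le\min(\frac12,2k/\ell)$ at primes $\ell$.
\end{prop}

\section{A matrix inequality}

We use the matrix Chernoff inequality \cite[Theorem 1.1]{Tro} in this form. Let $X_p$ be independent positive semidefinite matrices of order at most $n$, with $\|X_p\|\le B$ and $\|\sum\mathbb EX_p\|\le B$. Then, for $L\ge8$,
\begin{equation}\label{eq:chern}
\mathbb P\Big(\Big\|\sum X_p\Big\|>LB\Big)\le n\exp(-L).
\end{equation}
We iterate it, in the spirit of known bounds for random submatrices \cite{RV}.

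Let $\cP_1,\dots,\cP_t$ be disjoint finite sets, and let $M$ be a matrix with at most $n$ rows and at most $n$ columns. For each $i$, suppose that either every row or every column carries a \emph{mark of type $i$}, which is a pair $(p,\sigma)$ with $p\in\cP_i$. Let $\omega_p$ be independent random variables, with $\mathbb P(\omega_p=\sigma)\le1/P_i$ for every mark $(p,\sigma)$ of type $i$. Form $M_\omega$ by setting to zero each row and column that has a mark $(p,\sigma)$ with $\omega_p\ne\sigma$. For $J\subset\{1,\dots,t\}$, a \emph{$J$-block} is a submatrix obtained by prescribing the mark of type $i$ for each $i\in J$.

\begin{lemma}\label{lem:matrix}
Suppose that, for every $J$, every $J$-block has squared norm at most $B\prod_{i\notin J}P_i$. Then, for $L\ge8$,
\[
\mathbb P\big(\|M_\omega\|^2>L^tB\big)\le\big((n+1)^t-1\big)\exp(-L).
\]
\end{lemma}

\begin{proof}
We induct on $t$, the case $t=0$ being trivial. Say that the marks of type $t$ are on the rows. Let $M'$ be the matrix obtained by testing only the first $t-1$ types, and let $M'_{p,\sigma}$ consist of its rows marked $(p,\sigma)$. Put $B'=L^{t-1}B$. Apply the inductive hypothesis to $M$ and to its at most $n$ nonempty $\{t\}$-blocks. Outside an event of probability $(n+1)((n+1)^{t-1}-1)\exp(-L)$, we get
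\[
\|M'\|^2\le P_tB',\qquad\|M'_{p,\sigma}\|^2\le B'\quad\text{for all }p,\sigma.
\]
Condition on such an outcome. Then $M_\omega^*M_\omega$ is the sum over $p\in\cP_t$ of the independent matrices $(M'_{p,\omega_p})^*M'_{p,\omega_p}$, and its expectation is at most $P_t^{-1}(M')^*M'$. Now apply \eqref{eq:chern}.
\end{proof}

\section{A determinant equation}

\begin{defn}
Given $z$, $K$ and $\eta$, let $\cQ$ be the set of primes in $(z,2^{1/K}z)$. A squarefree integer $b$ is \emph{special} if $b=wu$, where $w$ is a product of $K$ primes of $\cQ$ and every prime factor of $u$ exceeds $b^\eta$.
\end{defn}

\begin{thm}\label{thm:II}
Fix $A\ge1$, $\delta>0$, $0<\eta<\frac13$, and integers $a\ge1$, $h\ne0$. There is $K_0=K_0(A,\eta)$ such that the following holds for any fixed $K,K_1\ge K_0$. Let $L=\log N$, and suppose
\[
L^{K_0}\le z\le L^{K_1},\qquad N^\delta\le V\le N,\qquad\exp(L^\delta)\le Y\le\exp(L^{1/3}).
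\]
If $\beta$ is supported on the special integers in $[Y,2Y)$ and $|\beta_b|\le1$, then
\[
\sum_{N<n\le2N}\Big|\sum_b\beta_b\Lambda_V^\flat\Big(\frac{bn+h}a\Big)\Big|^2\ll NY^2L^{-A}.
\]
\end{thm}

The proof takes up this section and the next. Implied constants may depend on all the fixed parameters, but an exponent written $L^{O(1)}$ depends only on $\eta$. It is therefore enough to prove the bound $NY^2L^{O(1)-A}$ with $K_0=9A$. Put
\[
X=NY,\qquad\kappa=z^K,\qquad U=Y/\kappa,\qquad W=L^A,\qquad Q=\kappa^3WL.
\]
Thus $\kappa<w<2\kappa$ and $u\asymp U$. Every fixed power of $L$, and in particular each of $\kappa,W,Q$, is $Y^{o(1)}$.

At the cost of a factor $L^{O(1)}$, the triangle inequality lets us assume that $u$ has exactly $r$ prime factors, where $1\le r\le1/\eta$. It also lets us replace $\Lambda_V^\flat(\cdot/a)$ by $G=\gamma*\xi$, where
\[
\gamma_c=1_{C<c\le2C}\sum_{aj\mid c,\ j>V^2}\mu(j),\qquad\xi_d=1_{D<d\le2D}1_{d>V}\Lambda(d),
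\]
with $CD\asymp X$ and $C,D\gg N^\delta$. Extend the sum to all integers $n$ and expand the square. By Proposition \ref{prop:div}, each pair $b,b'$ contributes $\ll NL^{O(1)}$, even with $|\gamma|*|\xi|$ in place of $G$. Only $O(Y^2/z)$ pairs have a common factor, and we discard them.

Color the primes of $\cQ$ at random with two colors, and the primes above $Y^\eta$ with $2r$ further colors. Write $b=wu$ and $b'=w'u'$. Consider the event that the primes of $w$ get the first color, those of $w'$ get the second, and the primes of $u$ and then of $u'$, each in increasing order, get the remaining colors in turn. Its probability is the same positive constant for all coprime pairs, and is $0$ for other pairs. So we may fix a coloring. We also put each of the $2r$ large primes in a dyadic range, at a cost of $L^{O(1)}$.

We arrive at the following setting. The sets $\cW$ and $\cW'$ consist of the products of $K$ distinct primes from two disjoint parts of $\cQ$. There are disjoint sets of primes $\cP_i\subset[P_i,2P_i)$, with $P_i\ge Y^\eta$, and
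\[
\cU=\cP_1\cdots\cP_r,\qquad\cU'=\cP_{r+1}\cdots\cP_{2r},\qquad P_1\cdots P_r\asymp P_{r+1}\cdots P_{2r}\asymp U.
\]
The coefficients $\beta$ and $\beta'$ are bounded by $1$ and supported on $\cW\cU\cap[Y,2Y)$ and $\cW'\cU'\cap[Y,2Y)$.

For coprime $b,b'$, the equations $cd'=b'n+h$ and $c'd=bn+h$ hold for some integer $n$ exactly when
\begin{equation}\label{eq:det}
m-m'=h(b-b'),\qquad\text{where }m=bcd',\quad m'=b'c'd.
\end{equation}
Let $\psi(y)=\max(0,1-|y|)$ and $\Delta=W/X$. On the solutions of \eqref{eq:det} we have $\psi(\log(m/m')/\Delta)=1+O(1/W)$, so inserting this weight costs $XYL^{O(1)-A}$. It remains to bound $\int_0^1\Sigma(\theta)\,d\theta$, where
\[
\Sigma(\theta)=\sum_{b,c,d,b',c',d'}\beta_b\beta'_{b'}\gamma_c\xi_d\gamma_{c'}\xi_{d'}\,\psi\Big(\frac{\log(m/m')}\Delta\Big)\e\big(\theta(m-m'-hb+hb')\big).
\]
Let $\fM\subset\RR/\ZZ$ be the set of $\theta$ within $Q/Y$ of a fraction with denominator at most $Q$, and let $\fm$ be its complement. The measure of $\fM$ is $\ll Q^3/Y$. Theorem \ref{thm:II} thus follows from the next two lemmas.

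\begin{lemma}\label{lem:minor}
We have $\int_\fm\Sigma(\theta)\,d\theta\ll XYL^{O(1)-A}$.
\end{lemma}

We prove this in the next section.

\begin{lemma}\label{lem:major}
For $\theta\in\fM$ and every fixed $B$, we have $\Sigma(\theta)\ll XY^2L^{-B}$.
\end{lemma}

\begin{proof}
Write $\theta=j/q+\theta'$ with $q\le Q$ and $|\theta'|\le Q/Y$. Absorb $\e(-\theta hb)$ and $\e(\theta hb')$ into $\beta$ and $\beta'$, and restrict each of the six variables to a class modulo $q$. Keeping the same names for the restricted sequences, we get $q^6$ sums of the form
\[
\sum_{m,m'}H(m)H'(m')\Psi(\log m,\log m'),\qquad\Psi(y,y')=\psi\Big(\frac{y-y'}\Delta\Big)\e\big(\theta'(\exp y-\exp y')\big),
\]
where $H=\beta*\gamma*\xi$ and $H'$ is similar. We claim that, for any fixed $B_1,B_2$ and $T=XL^{B_2}$,
\begin{equation}\label{eq:MR}
\int_{-T}^T|\widehat H(t)|^2dt\ll X^2Y^2L^{-B_1}.
\end{equation}
Fix a large $B_3$. By Proposition \ref{prop:mean} applied to $\gamma*\xi$, the $t$ with $|\widehat\beta(t)|\le YL^{-B_3}$ contribute $\ll TXY^2L^{O(1)-2B_3}$, which is acceptable.

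Let $\cT$ be a $1$-spaced set of the other $t$, and put $n=\lceil3L/\log Y\rceil$. The coefficients of $\widehat\beta^{\,n}$ are at most $n^{n(K+r)}$ in size, since each $b$ has $K+r$ prime factors. As $Y^n\ge T$, Proposition \ref{prop:mean} gives
\[
|\cT|Y^{2n}L^{-2B_3n}\ll L(2Y)^{2n}n^{n(K+r)}.
\]
Since $n\ll L^{1-\delta}$, we find $|\cT|=X^{o(1)}$. The last part of Proposition \ref{prop:mean} now bounds the integral of $|\widehat\xi|^2$ over these $t$ by $D^2L^{O(1)}$. Finally $\widehat\gamma(t)\ll CL^{-B_3}$, as we see by writing $c=ajj'$ and applying Proposition \ref{prop:mob} to the sum over $j>V^2$. This proves \eqref{eq:MR}.

Let $\Delta_1=L^{-B_4}/X$ and $\mathsf S(y)=\sum_{y<\log m\le y+\Delta_1}H(m)$. By Plancherel's theorem, $\int|\mathsf S|^2\ll\int|\widehat H(t)|^2\min(\Delta_1,|t|^{-1})^2dt$. The range $|t|>T$ gives $\ll Y^2L^{O(1)-B_2}$, by Proposition \ref{prop:mean}. Hence $\int|\mathsf S|^2\ll\Delta_1^2X^2Y^2L^{-B_5}$ for every fixed $B_5$, and likewise for $H'$.

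In the relevant range $\Psi$ has Lipschitz constant $O(QX)$. Replace $\Psi(\log m,\log m')$ by its mean over the square of side $\Delta_1$ with upper corner at that point. Only pairs with $|m-m'|\ll WY$ are affected, so the error is $\ll QWXY^2L^{O(1)-B_4}$. The new sum is at most
\[
\Delta_1^{-2}\iint_{|y-y'|\le\Delta}|\mathsf S(y)\mathsf S'(y')|\,dy\,dy'\ll WXY^2L^{-B_5}.
\]
Taking $B_4$ and $B_5$ large proves the lemma.
\end{proof}

\section{The minor arcs}

Put $s=\lfloor L^{1/3}\rfloor$ and $Z=\exp(L^{2/5})$, and let
\[
I(n)=\int_\fm\e(n\theta)\,d\theta=1_{n=0}+O(Q^3/Y).
\]
We will multiply \eqref{eq:det} by an auxiliary integer $E$. The saving comes from the fact that a product $Ew$ typically arises in about $s^K$ ways.

\begin{lemma}\label{lem:pad}
There is a nonempty set $\cE\subset[E_0,2E_0)$ of products of $s$ distinct primes of $\cQ$ such that $|\cE\cW|+|\cE\cW'|\ll L\kappa s^{-K}|\cE|$.
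\end{lemma}

\begin{proof}
Let $\Theta=\sum_{p\in\cQ}1/p\asymp1/\log z$. The reciprocal sum of all such products is at least $(\Theta-s/z)^s/s!\gg\Theta^s/s!$. They lie in at most $L$ dyadic ranges, so one range contains $\gg E_0\Theta^s/(L\,s!)$ of them. Let $\cE$ consist of these. An element of $\cE\cW\cup\cE\cW'$ is less than $4E_0\kappa$ and is an ordered product of $s+K$ primes of $\cQ$ in at least $(s+K)!/2^K$ ways. So there are $\ll E_0\kappa\Theta^{s+K}/(s+K)!$ such elements.
\end{proof}

Fix $Z_1,Z_2\ge1$ with $Z_1Z_2\asymp WE_0Y$, and give the plane the norm $\|x\|=\max_i|x_i|/Z_i$. For an integral linear form $\lambda$, put $\Gamma_n=\{x\in\ZZ^2:n\mid\lambda(x)\}$. This lattice has index $n$ if $\lambda$ is \emph{primitive modulo $n$}, that is, nonzero modulo each prime factor of $n$.

\begin{defn}\label{def:M}
A \emph{row} is a triple $(x,S,u)\in\ZZ^2\times\cE\cW\times\cU$ such that $\|x\|\le1$ and $x$ is nonzero modulo each prime factor of $u$. A \emph{column} $(x',S',u')$ is defined likewise with $\cW'$ and $\cU'$. The matrix $M=M(\lambda)$ has the entry
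\[
\beta_b\beta'_{b'}\,I\big(\det(x,x')/E-h(b-b')\big),\qquad b=wu,\quad b'=w'u',
\]
when the following conditions hold, and $0$ otherwise.
\begin{enumerate}
\item $S=Ew$ and $S'=Ew'$, with $E\in\cE$, $w\in\cW$, $w'\in\cW'$.
\item $\lambda$ is primitive modulo $SS'$, and $x\in\Gamma_S$, $x'\in\Gamma_{S'}$.
\item $\Gamma_E$ contains two independent vectors of norm at most $1$.
\end{enumerate}
Call $S$ \emph{thin} if $\Gamma_S$ has a nonzero vector of norm at most $Y^{-2/3}$. Form $M^\circ$ from $M$ by setting to zero the rows with thin $S$ and the columns with thin $S'$.
\end{defn}

Since $(w,w')=1$, the pair $S,S'$ determines $E,w,w'$. There are $Z^{O(1)}$ rows and columns. For $i\le r$, mark the row $(x,S,u)$ with the prime $p\in\cP_i$ dividing $u$ and the line spanned by $x$ modulo $p$. For $i>r$, mark the columns in the same way.

\begin{lemma}\label{lem:blocks}
For every $\lambda$, the hypothesis of Lemma \ref{lem:matrix} holds for $M^\circ$ with $B\ll Ws^K$, and for $M$ with $B\ll Q^8$.
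\end{lemma}

\begin{proof}
Let $\mu_1$ be the first minimum of $\Gamma_E$. By Proposition \ref{prop:lat},
\begin{equation}\label{eq:count}
\#\{y\in\Gamma_E:\|y\|\le\rho\}\ll1+\rho/\mu_1+\rho^2WY.
\end{equation}
Condition (3) gives $1/\mu_1\ll WY$. If $Ew$ is not thin, then $1/\mu_1\le2\kappa Y^{2/3}$, because $w\Gamma_E\subset\Gamma_{Ew}$.

Fix a $J$-block. Let $g$ and $g_0$ be the products of the primes prescribed for its columns and for its rows, so that $\prod_{i\notin J}P_i\asymp U^2/(gg_0)$. Split the block into an \emph{exact part}, coming from $1_{n=0}$ in $I(n)$, and a \emph{remainder}. We bound the sums of the absolute values in a row $(x,S,u)$; columns are treated symmetrically. There are $\ll s^K\kappa$ choices of $w\mid S$ and $w'$.

Consider the exact part with $w,w'$ fixed. Here $x'$ determines $u'$. It lies in the lattice $\Gamma'$ of points of $\Gamma_{Ew'}$ on the prescribed lines, which has index $n=w'g$ in $\Gamma_E$. The map $y\mapsto\det(x,y)/E$ is a homomorphism from $\Gamma'/n\Gamma_E$ to $\ZZ/n\ZZ$, and both groups have order $n$. It sends each $x'$ that occurs to $h(b-b')\equiv hb$, a unit. So if any $x'$ occurs, the map is bijective, and all the $x'$ are congruent modulo $n\Gamma_E$. By \eqref{eq:count} with $\rho=2/n$, the row sum is
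\begin{equation}\label{eq:exact}
\ll s^K\kappa\Big(1+\frac1{\kappa g\mu_1}+\frac{WY}{\kappa^2g^2}\Big),
\end{equation}
with $\mu_1$ the least of the minima that arise.

In the remainder there are $\ll U/g$ choices of $u'$, and $x'$ lies in a sublattice of index $g$ in $\Gamma_E$. So the row sum is
\begin{equation}\label{eq:rem}
\ll\frac{Q^3}Ys^K\kappa\frac Ug\Big(1+\frac1{\mu_1}+\frac{WY}g\Big).
\end{equation}
Both \eqref{eq:exact} and \eqref{eq:rem} are $\ll Q^4U/g$. The squared norm of a matrix is at most the product of its largest row sum and its largest column sum, so the assertion about $M$ follows.

Now consider $M^\circ$. If $g>1$, then $g\ge Y^\eta$ and \eqref{eq:rem} is $\ll Y^{-\eta/2}U/g$. The bound \eqref{eq:exact} is $\ll Ws^KU/g^2+Y^{o(1)}(1+Y^{2/3}/g)$. This is $\ll Ws^KU$ if $g=1$, and $\ll U/g$ if $1<g\le Y^{3/4}$.

If $g>Y^{3/4}$, we claim that a row has at most one exact entry. Suppose that $(x',S',u')$ and $(x'',S'',u'')$ both occur, using the divisors $w_1$ and $w_2$ of $S$. Then $\det(x,x')=h(Su-S'u')\equiv hSu\pmod g$, and likewise for $x''$. This residue is a unit, and $x',x''$ lie on the same line modulo each prime of $g$. Hence $x'\equiv x''\pmod g$. The vector $w_1w_2(x'-x'')/g$ lies in $\Gamma_S$ and has norm at most $8\kappa^2/g<Y^{-2/3}$, so it is zero. Then $S'u'=S''u''$, and the two columns agree. Thus the exact row sums are $\ll U/g$ whenever $g>1$.

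When $J\ne\emptyset$, one of $g,g_0$ exceeds $1$. Multiplying row and column sums, separately for the two parts, gives the required bound.

It remains to treat $J=\emptyset$. We show that $\|M^\circ\|\ll U$. Split $M^\circ$ into $O(\kappa^2)$ matrices according to $w,w'$. Each is a direct sum over $E$. Up to bounded diagonal factors, each summand is a submatrix of the kernel $I(\det(x,x')/E-j+j')$, indexed by pairs $(x,j)\in\Gamma_E\times\ZZ$ with $\|x\|\le1$. By Parseval's identity in $j$, its norm is at most
\[
\sup_{\theta\in\fm}\big\|\big(\e(\theta\det(x,x')/E)\big)_{x,x'}\big\|.
\]
In the basis of Proposition \ref{prop:lat}, the vectors lie in a box $|x_i|\le R_i$ with $R_1R_2\ll WY$ and $1\le R_i\ll\kappa Y^{2/3}$, and $\det(x,x')/E=\pm(x_1x_2'-x_2x_1')$. On this box the matrix is a tensor product of two of those in Proposition \ref{prop:exp}. Dirichlet's theorem gives an approximation to $\theta\in\fm$ with $Q<q\le Y/Q$. The norm is therefore $\ll WYL/Q$, and $\|M^\circ\|\ll\kappa^2WYL/Q=U$.
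\end{proof}

Let $T=T(\lambda)$ be obtained from $M$ by keeping a row only when $\lambda$ is primitive modulo $u$ and $x\in\Gamma_u$, and likewise for columns. Define $T^\circ$ from $M^\circ$ in the same way.

\begin{lemma}\label{lem:most}
Let $C_1\gg N^\delta$. For all but a proportion $Z^{O(1)}\exp(-\sqrt L)$ of the forms $\lambda$ with coefficients in $[-C_1,C_1]$, we have
\begin{equation}\label{eq:norms}
\|T^\circ\|^2\ll L^{2r}Ws^K,\qquad\|T\|^2\ll L^{2r}Q^8.
\end{equation}
\end{lemma}

\begin{proof}
First choose $\lambda$ uniformly modulo a common multiple of all the numbers $SS'uu'$. Its components at different primes are independent. Those at the primes of $\cQ$ determine $M$, and we condition on them. For $p\in\cP_i$, let $\omega_p$ be the kernel of $\lambda$ modulo $p$. It equals a given line with probability at most $1/p$, and $T=M_\omega$. Let $B\ge1$ be the bound for $\|T\|^2$ supplied by Lemmas \ref{lem:matrix} and \ref{lem:blocks}. It fails with probability at most $Z^{O(1)}\exp(-L)$, and $\|T\|\le Z^{O(1)}$ always. So, with $R=\lfloor\sqrt L\rfloor$,
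\[
\mathbb E\operatorname{tr}(TT^*)^R\le Z^{O(1)}B^R+Z^{O(R)}\exp(-L)\le Z^{O(1)}B^R.
\]
An entry of $T$ depends only on $\lambda$ modulo $SS'uu'$. The trace is thus a sum of $Z^{O(R)}$ terms, each bounded by $1$ and periodic in $\lambda$ with period at most $Z^{O(R)}=N^{o(1)}$. Its mean over $[-C_1,C_1]^2$ therefore differs from the expectation above by $o(1)$. By Markov's inequality, $\|T\|^2>3B$ for a proportion at most $Z^{O(1)}3^{-R}$ of these forms. The argument for $T^\circ$ is the same.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:minor}]
Of the sequences $\gamma,\xi$ we use only the supports and the bounds $|\gamma_n|,|\xi_n|\ll L\tau(n)$, so we may assume $C\le D$. A \emph{left point} is a tuple $(S,u,c,d)$ with $S\in\cE\cW$, $u\in\cU$, $C<c\le2C$ and $D<d\le2D$. It has the vector $v=(Suc,d)$ and the weight $f=\gamma_c\xi_d$. Define right points, $v'$ and $f'$ likewise. With $\mathcal N=(|\cE\cW|+|\cE\cW'|)UX$, the sums of $|f|^2$ and $|f|^4$ over all points are $\ll\mathcal NL^{O(1)}$.

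Repeat each term of $\int_\fm\Sigma$ once for every $E\in\cE$, and attach to it the points with $S=Ew$ and $S'=Ew'$. Then
\[
\det(v,v')=E(m-m'),\qquad\frac{v_1/v_2}{v_1'/v_2'}=\frac m{m'}.
\]
Partition $\RR$ into intervals of length $\Delta$, shifted at random, and group the points into \emph{cells} according to the interval containing $\log(v_1/v_2)$. The weight $\psi$ is the probability that the two points share a cell. So it suffices to fix the partition and bound the sum over pairs in a common cell.

\emph{Coordinates.} Take a cell containing two independent vectors, and choose a vector $v^0$ in it. All its vectors lie in a parallelogram $|y_2|\le2D$, $|\det(v^0,y)|\ll WE_0Y$, of area $\asymp WE_0Y$, on which $|y_1|\le C_1$ with a fixed $C_1\asymp E_0YC$. Apply Proposition \ref{prop:lat} to $\ZZ^2$ and this body. We get a basis $\mathbf e_1,\mathbf e_2$ inside the body, of determinant $1$. We also get powers of two $Z_1,Z_2\ge1$, with $Z_1Z_2\asymp WE_0Y$, such that the body is contained in and comparable to the box $\|x\|\le1$. Let $\lambda(x)$ be the first coordinate of $x_1\mathbf e_1+x_2\mathbf e_2$. This form is primitive, with coefficients in $[-C_1,C_1]$.

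Map a point with $v=x_1\mathbf e_1+x_2\mathbf e_2$ to $(x,S,u)$. The map is injective, and $Su\mid\lambda(x)$. The sum over the cell is then the bilinear form of $T(\lambda)$ evaluated at $f$ and $f'$, apart from some omitted terms.

\emph{Omitted terms.} If a cell has no two independent vectors, or if condition (3) of Definition \ref{def:M} fails, then $m=m'$. If $x$ vanishes modulo a prime $p\mid u$, or $x'$ modulo a prime $p\mid u'$, then $p$ divides both $m$ and $m'$. No such term satisfies \eqref{eq:det}, so its value of $I$ is $\ll Q^3/Y$. Given $m$, there are $\ll LWY^{1-\eta}$ such $m'$ with $|m-m'|\ll WY$, and conversely. By the usual divisor estimates, these terms contribute $\ll XY^{1-\eta/2}$ for each $E$.

\emph{Exceptional cells.} Call a cell exceptional if \eqref{eq:norms} fails for it. There are $Z^{O(1)}$ choices of $Z_1,Z_2$, and then, by Lemma \ref{lem:most}, at most $C^2Z^{O(1)}\exp(-\sqrt L)$ choices of $\lambda$. Since $\lambda(x)=Suc$ for some $x$ in the box, $\lambda$ has a coefficient of size at least $C/Z^{O(1)}$. The pair of second coordinates of $\mathbf e_1,\mathbf e_2$ is determined up to a multiple of the pair of first coordinates, so it has at most $Z^{O(1)}D/C$ values. The exceptional cells thus contain at most $XZ^{O(1)}\exp(-\sqrt L)$ points. By Cauchy's inequality and the bound $\|T\|\le Z^{O(1)}$, they contribute $O(X)$.

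\emph{Thin points.} Suppose that $S$ is thin in the cell of $(S,u,c,d)$. In the original coordinates, a short vector of $\Gamma_S$ is $(Sy_1,y_2)$, where $y\ne0$ satisfies
\[
|y|_*:=\max\Big(\frac{|y_1|}{UC},\frac{|y_2|}D\Big)\ll Y^{-2/3},\qquad|ucy_2-dy_1|\ll\frac{WE_0Y^{1/3}}S\ll Y^{1/3}.
\]
The second bound forces $y_1y_2\ne0$. Write $y=jy^0$ with $y^0$ primitive. Given $y^0$, there are $\ll Y^{-2/3}/|y^0|_*$ choices of $j$ and $\ll Y^{1/3}$ values of $ucy_2-dy_1$. These confine $(uc,d)$ to a line, which has $\ll1/|y^0|_*$ integer points in range. At most $4\rho^2UCD$ vectors $y^0$ off the axes have $|y^0|_*\le\rho$, so $\sum|y^0|_*^{-2}\ll UXL$. Hence there are $\ll Y^{-1/3}UXL$ possible pairs $(uc,d)$. By Cauchy's inequality, the sum of $|f|^2$ over the thin points is $\ll\mathcal NY^{-1/6}L^{O(1)}$, and likewise for $f'$.

In each remaining cell, use the bound for $T^\circ$ when neither point is thin, and the bound for $T$ otherwise. Summing over the cells with Cauchy's inequality gives
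\[
|\cE|\,\Big|\int_\fm\Sigma\Big|\ll\mathcal NL^{O(1)}\big((Ws^K)^{1/2}+Q^4Y^{-1/12}\big)+|\cE|XY^{1-\eta/2}.
\]
By Lemma \ref{lem:pad}, $\mathcal N\ll Ls^{-K}|\cE|XY$. Since $W^{1/2}s^{-K/2}\ll L^{A/2-K/6}\le L^{-A}$, the lemma follows. This also finishes the proof of Theorem \ref{thm:II}.
\end{proof}

\section{Prime tuples}

We first evaluate the sums that remain when $\Lambda$ is replaced by $\Lambda^\sharp$. Let $L=\log N$, $\theta_i=10^{-i-1}$ and $V_i=N^{2\theta_i}$. Let $f_0(y)=y,f_1,\dots,f_t$ be pairwise nonproportional linear polynomials. Suppose that each has coprime integer coefficients of size at most $N^{1/2}$ and a positive leading coefficient. Put
\[
\fS_t(q,y_0)=\prod_\ell\Big(1-\frac1\ell\Big)^{-t-1}\operatorname{meas}\{y\in y_0+q\ZZ_\ell:\ell\nmid f_0(y)\cdots f_t(y)\},
\]
where $\ell$ runs over the primes and $\ZZ_\ell$ has measure $1$.

\begin{lemma}\label{lem:I}
For fixed $t,A,B$, with $\mathcal I$ running over the subintervals of $(N,2N]$,
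\[
\sum_{q\le N^{\theta_t}}\tau(q)^B\max_{y_0,\mathcal I}\Big|\sum_{\substack{y\in\mathcal I\\y\equiv y_0\ (q)}}\Lambda(y)\prod_{i=1}^t\Lambda_{V_i}^\sharp(f_i(y))-|\mathcal I|\fS_t(q,y_0)\Big|\ll NL^{-A}.
\]
\end{lemma}

\begin{proof}
The case $t=0$ is the Bombieri--Vinogradov theorem, with divisor weights inserted by Cauchy's inequality. Let $t\ge1$ and $V=V_t$, so that $q\le V^{1/2}$. For $n\le V^3$, the conditions $n\mid f_t(y)$ and $y\equiv y_0\pmod q$ define at most one class modulo $[q,n]\le N^{\theta_{t-1}}$. Expand $\Lambda_V^\sharp$, and use induction and partial summation. Up to an acceptable error, the sum over $y$ is
\begin{equation}\label{eq:I}
\fS_{t-1}(q,y_0)\int_{\mathcal I}\Big(\sum_{d\le V^2}\mu(d)\rho(d)\log\frac{f_t(y)}d-\sum_{d'\le V}\Lambda(d')\sum_{d\le V^2}\mu(d)\rho(dd')\Big)dy.
\end{equation}
Here $\rho(n)$ is the probability that $n\mid f_t(y)$, when $y$ is uniform on the product of the sets defining $\fS_{t-1}(q,y_0)$. If one of those sets is empty, both main terms vanish. The function $\rho$ is multiplicative, with $\rho(\ell^j)\ll(q,\ell^j)\ell^{-j}$. Also $\rho(\ell)=1/\ell+O(\ell^{-2})$, unless $\ell$ divides $q$ or the product of the leading coefficients and resultants, which is $N^{O(1)}$.

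Write $\mu\rho$ as the convolution of $\mu(n)/n$ with $\vartheta$, so that $\vartheta(\ell^j)=(1/\ell-\rho(\ell))\ell^{1-j}$. For $\alpha=0$ and $\alpha=\frac14$, we have $\sum|\vartheta(n)|n^\alpha\ll\tau(q)^2q^\alpha\exp(O(L^{1/4}))$. So the terms with $n>V^{3/4}$ are negligible, and for $V\le x\le V^2$ the prime number theorem gives
\[
\sum_{d\le x}\mu(d)\rho(d)\ll\epsilon_q,\qquad-\sum_{d\le x}\mu(d)\rho(d)\log d=\prod_\ell\frac{1-\rho(\ell)}{1-1/\ell}+O(\epsilon_q),
\]
where $\epsilon_q=\tau(q)^2\exp(-c\sqrt L)$ with some $c>0$. The first estimate still holds if $d$ is required to be coprime to a given prime. For $d'=\ell^j\le V$, splitting according to whether $\ell\mid d$ shows that $\sum_d\mu(d)\rho(dd')\ll\rho(d')\epsilon_q$. Moreover $\sum_{d'\le V}\Lambda(d')\rho(d')\ll L^2$ and $\fS_{t-1}(q,y_0)\ll L/q$. Thus \eqref{eq:I} is $|\mathcal I|\fS_t(q,y_0)+O(NL^3\epsilon_q/q)$, which suffices.
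\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
With $h_{ij}=a_{ij}d_{ij}-b_{ij}c_{ij}\ne0$, we have
\begin{equation}\label{eq:factor}
a_{ij}F_{ij}(x,y)=(a_{ij}x+c_{ij})(a_{ij}y+b_{ij})+h_{ij}.
\end{equation}
We choose the primes in order, arranging that each one supplies special multipliers in \eqref{eq:factor} for all the later ones.

Let $\cG_i$ be the set of primitive parts of the polynomials $a_{ij}y+c_{ij}$ with $j>i$. None is proportional to $y$, because $c_{ij}\ne0$. Choose $\ell_0>3k$ larger than all the $a_{ij}$, $|c_{ij}|$, $|h_{ij}|$ and the absolute values of the resultants of distinct members of each $\cG_i$. By hypothesis, there is $x^0\in\ZZ^k$ at which $x_1\cdots x_k\prod F_{ij}$ has no prime factor up to $\ell_0$. We may assume that $g(x_i^0)\ne0$ for all $g\in\cG_i$.

Let $q_0$ be a power of $\prod_{\ell\le\ell_0}\ell$ so high that, for each $g\in\cG_i$, the $\ell_0$-smooth part of $g(y)$ is constant on the class $y\equiv x_i^0\pmod{q_0}$. Let $g^*(y)$ be $g(y)$ with that part removed. On this class, $a_{ij}y+c_{ij}$ is a fixed multiple of some $g^*(y)$.

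Put $\cL=\log N_k$ and $\eta=\theta_k/(2s_0)$, with $s_0$ as in Proposition \ref{prop:sieve}. Choose $A$ large in terms of $k$, then $K$ large in terms of $A$ and $k$, and let $z=\cL^{K+1}$. These parameters define the special integers.

Let $\cX_j$ be the set of tuples of primes $(p_1,\dots,p_j)$ such that
\begin{itemize}
\item $N_i<p_i\le2N_i$ and $p_i\equiv x_i^0\pmod{q_0}$ for $i\le j$,
\item $F_{ii'}(p_i,p_{i'})$ is prime for $i<i'\le j$,
\item $g^*(p_i)$ is special for $i\le j$ and $g\in\cG_i$.
\end{itemize}
Starting from the empty tuple, we prove by induction that
\begin{equation}\label{eq:ind}
|\cX_j|\gg N_1\cdots N_j\cL^{-(2k+1)j}.
\end{equation}

Let $N=N_j$ and $L=\log N\ge\cL^{4^{-k}}$. For a tuple in $\cX_{j-1}$, put $f_i(y)=F_{ij}(p_i,y)$. The coefficients of $f_i$ are coprime: a common prime factor would divide $h_{ij}$, and the choice of $x^0$ excludes such primes. Since $h_{ij}\ne0$, the root of $f_i$ determines $p_i$. After discarding $O(N_1\cdots N_{j-1}/N_1)$ tuples, we may therefore assume that $y$, the $f_i$ and the members of $\cG_j$ are pairwise nonproportional.

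\emph{The sieve weight.} Let $\mathbf w=(w_g)_{g\in\cG_j}$ run over the families of pairwise coprime products of $K$ distinct primes of $\cQ$. The conditions $y\equiv x_j^0\pmod{q_0}$ and $w_g\mid g(y)$ define one class $y_{\mathbf w}$ modulo $q_{\mathbf w}=q_0\prod w_g$. With the weights of Proposition \ref{prop:sieve} for $D=N^{\theta_k}$, put
\[
\varpi(y)=\sum_{\mathbf w:\ y\equiv y_{\mathbf w}\ (q_{\mathbf w})}\ \sum_{\substack{d\mid\prod g(y)\\(d,q_{\mathbf w})=1}}\lambda_d^-.
\]
This does not depend on $p_1,\dots,p_{j-1}$, and $|\varpi(y)|\le\prod\tau(g(y))^2$. The inner sum is at most $1$. It can be positive only if, for each $g$, the primes in $(\ell_0,N^{2\eta}]$ dividing $g(y)$ are exactly those of $w_g$. Hence $\varpi(y)\le1$. If $\varpi(y)>0$, then each $g^*(y)$ is special or is divisible by the square of a prime exceeding $z$.

\emph{The main term.} Apply Lemma \ref{lem:I} with $t=j-1$ to the moduli $q_{\mathbf w}d$. The number of families $\mathbf w$ is at most a fixed power of $L$, and each $d$ involves at most $\tau(d)^k$ classes, so the errors are negligible. The main term for $\mathbf w$ is $N\fS_t(q_{\mathbf w},y_{\mathbf w})\sum\lambda_d^-\rho(d)$. Here $\rho$ is multiplicative, vanishes at the primes of $q_{\mathbf w}$, and satisfies $0\le\rho(\ell)\le k/(\ell-k)$ elsewhere. By Proposition \ref{prop:sieve}, the sum over $d$ is $\gg L^{-k}$.

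Exclude the $O(\cL)$ primes of $\cQ$ that divide a resultant of some $g$ with some $f_i$. If $\mathbf w$ avoids them, then $\fS_t(q_{\mathbf w},y_{\mathbf w})\gg1/q_{\mathbf w}$, since each prime $\ell\nmid q_{\mathbf w}$ contributes at least $(1-j/\ell)(1-1/\ell)^{-j}$. The sum of $1/q_{\mathbf w}$ over such $\mathbf w$ is $\gg(\log z)^{-kK}\gg1/\cL$. Thus, uniformly in the tuple,
\begin{equation}\label{eq:sharp}
\sum_{N<y\le2N}\varpi(y)\Lambda(y)\prod_{i<j}\Lambda_{V_i}^\sharp(f_i(y))\gg N\cL^{-k-1}.
\end{equation}

\emph{Passing to primes.} Sum \eqref{eq:sharp} over the tuples, and replace the factors $\Lambda^\sharp$ by $\Lambda$ one at a time. To bound the change at the $i$th factor, fix all coordinates other than $p_i$. We get a sum
\[
\sum_y\alpha(y)\sum_{p_i}\Lambda_{V_i}^\flat\big(F_{ij}(p_i,y)\big),
\]
where $p_i$ runs over a set independent of $y$, and $\alpha$ is independent of $p_i$. By H\"older's inequality and Proposition \ref{prop:div}, $\sum|\alpha(y)|^2\ll N\cL^{O_k(1)}$, with an exponent independent of $K$.

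By \eqref{eq:factor}, $F_{ij}(p_i,y)=(bn+h_{ij})/a_{ij}$. Here $b=g^*(p_i)\asymp N_i$ is special, and $n\asymp N$ is a fixed multiple of $a_{ij}y+b_{ij}$. Since $\log N_i=L^{4^{i-j}}$, Theorem \ref{thm:II} applies on each of boundedly many dyadic ranges of $b$ and $n$. With Cauchy's inequality, it bounds the total change by $N_1\cdots N_j\cL^{O_k(1)}L^{-A/2}$. This is negligible when $A$ is large.

Each term of the resulting sum is at most $O(\cL^k)$. So there are $\gg N_1\cdots N_j\cL^{-(2k+1)j}$ tuples $(p_1,\dots,p_{j-1},y)$ in which $\varpi(y)>0$ and $y$ and all the $f_i(y)$ are prime powers. For given $p_1,\dots,p_{j-1}$, proper prime powers and nonsquarefree values $g^*(y)$ account for $O(N/z)$ of these $y$. As $K$ is large, removing them leaves \eqref{eq:ind}. The case $j=k$ is the theorem.
\end{proof}

\section{Coincidences near 2}

We now return to cyclotomic polynomials. The construction extends the near misses $\Phi_{pq}-\Phi_r$ of \cite{PRS}.

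\begin{proof}[Proof of Theorem \ref{thm:cyc}]
Let $0<\eps<\frac12$, and let $P$ be large in terms of $\eps$. For a set $\cT$ of primes exceeding $P$, put
\[
E_\cT(x)=(x-1)^2\prod_d(1-x^{-d})^{\mu(d)},
\]
where $d>1$ runs over the squarefree products of primes of $\cT$. Let $x\in[2-\eps,2]$.

Suppose that $\cT\ne\cT'$, and let $p$ be the least prime in their symmetric difference. Then $\log(E_\cT/E_{\cT'})$ is a sum of terms $\pm\log(1-x^{-d})$ over distinct odd $d\ge p$, including $d=p$. The later terms total at most $|\log(1-x^{-p})|/(x^2-1)$ in absolute value, so the first one dominates. Hence $E_\cT(x)\ne E_{\cT'}(x)$. Comparison with the empty set also shows that $E_\cT(2)>1$ when $\cT\ne\emptyset$.

Since $P$ is large, $E_\cT$ is strictly increasing on $[2-\eps,2]$, and $E_\cT(2-\eps)<1$. So each infinite $\cT$ gives a unique $x_\cT\in(2-\eps,2)$ with $E_\cT(x_\cT)=1$, and different sets give different points.

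Let $m_0$ be the product of the first $2n$ primes of $\cT$. Theorem \ref{thm:main} applies to $\phi(m_0)(x-1)(y-1)-1$, which equals $-1$ at $(1,1)$. It gives primes $q>p>m_0$ such that $r=\phi(m)-1$ is prime, where $m=m_0pq$. Since $\mu(m)=1$,
\[
\frac{\Phi_m(x)}{\Phi_r(x)}=\frac{(x-1)^2}{1-x^{-r}}\prod_{d\mid m,\ d>1}(1-x^{-d})^{\mu(d)}.
\]
As $n\to\infty$, this tends uniformly to $E_\cT(x)$. So $\Phi_m-\Phi_r$ has roots tending to $x_\cT$, and $x_\cT$ lies in the closure of $\mathcal S$. The negatives of these roots are roots of $\Phi_{2m}-\Phi_{2r}$. Since $\mathcal S\subset[-2,2]$ by \cite[Theorem 1.1]{PRS}, the proof is complete.
\end{proof}

Some natural questions remain. Our primes have very different sizes, and we do not obtain the expected asymptotic count. The method needs $p$ to grow with $q$, so it does not show that $pq-p-q$ is prime infinitely often for any fixed $p$. Finally, we have not addressed whether the lower bound $\frac12$ in \cite{PRS} for nonzero real coincidences is best possible.

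\end{document}
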